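\documentclass[journal]{IEEEtran}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Lemma}{Lemma}
\newcommand{\X}{\mathcal{X}}
\newcommand{\ca}{\mathsf{a}}
\newcommand{\cb}{\mathsf{b}}
\newcommand{\cu}{\mathsf{u}}
\newcommand{\cx}{\mathsf{x}}
\newcommand{\cg}{\mathsf{g}}
\newcommand{\cS}{\mathsf{S}}
\newcommand{\cC}{\mathsf{C}}
\newcommand{\one}{\mathsf{1}}
\newcommand{\zero}{\mathsf{0}}
\newcommand{\eps}{\epsilon}

\begin{document}

\title{Sliding comparison: Threshold saturation for arbitrary sparse
observation models, with an application to polarization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A comparison argument, called sliding, is used to show that spatial coupling
removes the gap between belief propagation (BP) and optimal decoding in every
sparse inference problem with Poisson degrees. The problem is to recover
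independent symbols from noisy observations, each depending on $k$ randomly
chosen symbols through an arbitrary kernel. No linearity, symmetry or convexity
is assumed. With coupling width $m$, and with the number of observations
multiplied by about $1+k/m$, BP matches in $m^2$ rounds the optimal decoder of
the coupled problem, for every loss function. The coupled and uncoupled problems
are then shown to be equivalent as $m$ grows. It follows that the mutual
information per symbol has a limit in every such problem, and that density
evolution gives this limit with error $O(1/m)$. The limit also exists for the
sparse stochastic block model with arbitrary parameters. As an application, a
single sparse random transform polarizes every source in sorted order and yields
rateless codes that approach the Shannon limit under BP.
\end{abstract}

\section{Introduction and overview}

A random-coding theorem tells us what an optimal decoder can achieve, but not how
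to achieve it with a feasible amount of computation. Ar{\i}kan's polar codes
\cite{Arikan} solved this problem for binary-input memoryless channels by a
recursive linear construction. His paper ends by asking whether polarization
persists when channels are combined at random, and what can be gained from belief
propagation (BP). Behind both questions lies a more general one. When the
observations are sparse and random, can a low-complexity decoder do as well as
the optimal decoder?

On an unstructured random graph, BP often needs strictly more observations than
the optimal decoder. Spatial coupling is known to close this gap in a number of
models, an effect called threshold saturation. The known proofs rely on features
of the model at hand, and Kudekar, Richardson and Urbanke \cite{KRU13} asked for
a common framework. This paper proves threshold saturation for all sources and
all observation kernels at once. The present section sets up the problem and
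states the results.

\subsection{Preliminaries}

Let $\X$ be an alphabet of size $q$, $2\le q<\infty$, and let $\mathcal P$ be the
set of probability vectors on $\X$. Entropies are measured in base $q$, and $h_b$
is the binary entropy function in this base.

A \emph{source} is a pair $(X,Y)$ with $X\in\X$ and with side information $Y$ in
any standard Borel space. A \emph{kernel} is a transition law
$W(z|x_1,\dots,x_k)$ with $k\ge2$ arguments in $\X$ and a finite output alphabet.
A finite mixture of kernels, possibly of different arities, is again a kernel,
since the choice can be reported in the output.

Sans-serif letters denote channels with input alphabet $\X$; their input is
always drawn from $P_X$. The channel from $X$ to $Y$ is $\cS$, the noiseless
channel is $\one$, and the channel with constant output is $\zero$. We write
$\ca\preceq\cb$ if $\ca$ is \emph{degraded} with respect to $\cb$, that is, if
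the output of $\ca$ can be simulated from that of $\cb$. The mixture
$\sum_l c_l\ca_l$ picks $l$ with probability $c_l$, uses $\ca_l$, and reports $l$
along with the output.

A \emph{risk function} is a continuous concave function $R$ on $\mathcal P$. The
error probability $1-\max_xp(x)$ and the entropy are examples, as is the least
expected loss for any bounded loss function. We write $R(\ca)$ for the mean of
$R$ at the posterior law of the input of $\ca$. By Jensen's inequality,
$\ca\preceq\cb$ implies $R(\ca)\ge R(\cb)$.

Let $X_1,\dots,X_k$ be independent with law $P_X$, let $A_l$ be the output of
$\ca_l$ on $X_l$, and let $Z$ be the output of $W$ on $X_1^k$. Define
\begin{align*}
F(\ca_1,\dots,\ca_k)&=I(X_1^k;Z|A_1^k)\\
&=H(Z|A_1^k)-H(Z|X_1^k),
\end{align*}
and $F(\ca)=F(\ca,\dots,\ca)$. The function $F$ takes values in $[0,k]$, is
linear under mixtures in each argument, and does not increase when an argument is
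replaced by a better channel. Also, $F(\one)=0$.

\subsection{Sparse observation models}

\subsubsection{The uncoupled model}
There are $N$ independent copies $(X_v,Y_v)$ of the source and a Poisson number,
with mean $\theta N$, of \emph{factors}. Each factor picks $k$ symbols
independently and uniformly and passes them through $W$. We call $\theta$ the
\emph{density}. The observation $O$ consists of all $Y_v$, the symbols' indices
picked by each factor, and the outputs of the factors. We write $p_v$ for the
posterior law of $X_v$ given $O$.

\subsubsection{The coupled model}
Fix an integer $m\ge2$ and put
\[
r=1-1/m,\qquad n=m^2,\qquad \theta^+=\theta\,r^{1-k}.
\]
For each integer $i\le n$ there is a block of $N$ independent copies of the
source. The blocks with $i\le0$ form the \emph{seed}, and their symbols are part
of $O$. For each $j=1,\dots,n$ there is a Poisson number, with mean $\theta N$,
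of factors of \emph{position} $j$. Such a factor picks each of its $k$ arguments
independently, by drawing $G$ with
\begin{equation}\label{eq:G}
P(G=l)=(1-r)r^l,\qquad l\ge0,
\end{equation}
and taking a uniform symbol of block $j-G$. The expected fraction of arguments
that fall in the seed is less than $1/m$.

We run $n$ rounds of BP (the sum-product algorithm) on this graph and denote its
estimate of $p_v$ by $\hat p_v$. The cost is linear in $N$. As $N\to\infty$, the
law of $\hat p_v$ for $v$ in block $i$ converges to the law of the posterior of a
channel $\cx_i(\theta)$, which is given by an explicit recursion in
Sect.~\ref{sec:recursion}. We put $\cx_i(\theta)=\one$ for $i\le0$. For any
sequence of channels $(\ca_i)_{i\le n}$ we write
\[
\bar\ca_j=\sum_{l\ge0}(1-r)r^l\,\ca_{j-l}.
\]

\subsubsection{Pinning}
To \emph{pin} a source at level $\eps\ge0$ is to reveal $X$ a Poisson number of
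times, with mean $\eps$, as part of the side information. The result is again a
source.

\subsection{Threshold saturation}

The first result says that a slight increase in density is worth more than the
whole difference between BP and the optimal decoder.

\begin{Theorem}\label{thm:BP}
In the coupled model of density $\theta$, for every source, kernel and risk
function, and for $v$ in any block $i\in\{1,\dots,n\}$,
\begin{align*}
R(\cx_i(\theta^+))&\le\liminf_{N\to\infty}E[R(p_v)]\\
&\le\limsup_{N\to\infty}E[R(p_v)]\le R(\cx_i(\theta)).
\end{align*}
\end{Theorem}

The proof is in Sect.~\ref{sec:sliding}. The next two theorems, proved in
Sect.~\ref{sec:proofs}, concern the uncoupled model. Define
\[
\iota_m(\theta)=\frac1n\sum_{j=1}^nF(\bar\cx_j(\theta)).
\]

\begin{Theorem}\label{thm:limit}
In the uncoupled model, for every source, kernel and density, the limit
$h(\theta)=\lim_{N\to\infty}\frac1NH(X_1^N|O)$ exists. For every $m\ge2$,
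\[
\Big|h(\theta)-H(X|Y)+\int_0^\theta\iota_m(\tau)\,d\tau\Big|
\le\frac{\theta k^2}{m}.
\]
\end{Theorem}

\begin{Corollary}\label{cor:sbm}
Let $X_1,\dots,X_N$ be i.i.d.\ with any law on $\X$, and let $c$ be any symmetric
nonnegative function on $\X^2$. Let $\Gamma$ be the graph in which, given
$X_1^N$, each pair $\{u,v\}$ is independently an edge with probability
$c(X_u,X_v)/N$. Then $\frac1NI(X_1^N;\Gamma)$ converges.
\end{Corollary}

Now pin the source at level $\eps$. Let $R_N(\theta,\eps)=E[R(p_v)]$ be the
optimal risk in the uncoupled model, and let
$R^{\rm BP}_m(\theta,\eps)=\frac1n\sum_{i=1}^nR(\cx_i(\theta))$ be the asymptotic
risk of BP in the coupled model.

\begin{Theorem}\label{thm:saturation}
Fix a source, a kernel and $\theta$. For all $\eps\ge0$ outside a countable set,
and for every risk function, the limit $R_\infty=\lim_NR_N(\theta,\eps)$ exists
and
\begin{equation}\label{eq:sat1}
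\limsup_{m\to\infty}R^{\rm BP}_m(\theta^+,\eps)\le R_\infty
\le\liminf_{m\to\infty}R^{\rm BP}_m(\theta,\eps).
\end{equation}
Hence, for every $\eps>0$,
\begin{equation}\label{eq:sat2}
\limsup_{m\to\infty}R^{\rm BP}_m(\theta^+,\eps)
\le\liminf_{N\to\infty}R_N(\theta,0).
\end{equation}
When $R$ is the entropy, we have for all $m$ and $\eps>0$
\begin{equation}\label{eq:sat3}
R^{\rm BP}_m(\theta^+,\eps)\le\liminf_{N\to\infty}R_N(\theta,0)
+\frac{\theta k^2}{m\eps}.
\end{equation}
\end{Theorem}

Thus, whatever the optimal decoder achieves on the unstructured graph, BP
achieves on the coupled graph, at the price of an arbitrarily small fraction of
additional observations and known symbols.

\subsection{Polarization and coding}

Let $q$ be prime and $\X=\mathbb Z_q$. Arrange $K=nN$ source symbols in blocks
$1,\dots,n$ and set the seed symbols to zero. Generate sums $S_1,S_2,\dots$
independently: each takes a uniform position $j\in\{1,\dots,n\}$, picks $k$
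symbols as in the coupled model, and adds them modulo $q$. Send $S_l+B_l$ over a
discrete memoryless channel (DMC) $W_0$ with input alphabet $\mathbb Z_q$, where
the $B_l$ are independent, uniform and known to the receiver. Let $I(W_0)$ be the
mutual information of $W_0$ for a uniform input, and put $c_q=1-\cos(2\pi/q)$.

\begin{Theorem}\label{thm:coding}
Given $\eps\in(0,1/2]$ and $T\ge1$, let
\[
k=\Big\lceil\frac{3}{c_q\eps}\ln\frac{8qT}{\eps}\Big\rceil,\qquad
m=\Big\lceil\frac{6Tk}{\eps^2}\Big\rceil.
\]
For every source, every $W_0$, and every $\tau\le T$ with
$\tau I(W_0)\ge H(X|Y)+\eps$, BP applied to the first $\lceil\tau K\rceil$
channel outputs has average symbol error probability at most $\eps+o(1)$ as
$N\to\infty$.
\end{Theorem}

The encoder depends on neither the source, the channel nor the rate, so there is
no code construction step. In the noiseless case the transform polarizes, and the
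indices come out sorted.

\begin{Corollary}\label{cor:polar}
Take $T=2$. Let $H_l$ be the entropy of $S_l$ given $S_1^{l-1}$, the side
information, and the random choices that define the sums. For every source, with
$h=H(X|Y)$,
\[
\limsup_{N\to\infty}\frac1K\sum_{l\ge1}\big|H_l-1_{\{l\le hK\}}\big|
\le4\eps+2h_b(\eps).
\]
\end{Corollary}

Both statements are proved in Sect.~\ref{sec:coding}. We also show there that an
outer code gives vanishing block error probability at all rates below the
capacity of any DMC.

\subsection{Relations to previous work}

Coupled codes go back to Felstr\"om and Zigangirov \cite{FZ}. Threshold
saturation was proved for the erasure channel in \cite{KRU11} and for binary
symmetric-output channels in \cite{KRU13}. Proofs by potential functions were
given for scalar recursions in \cite{YJNP}, for irregular binary codes in
\cite{KYMP}, and for compressed sensing in \cite{DJM}. Recent work treats codes
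over finite fields \cite{LyuHe} and MacKay--Neal codes \cite{Kasai}. These
arguments use a scalar state, or linear constraints together with a symmetric
channel. Theorem~\ref{thm:BP} uses no potential function and no information about
the fixed points of the recursion. In exchange, it needs Poisson degrees and the
geometric window \eqref{eq:G}, so it does not contain the results just cited.
Universal rateless codes based on coupling were conjectured to exist by Aref and
Urbanke \cite{AU}; Theorem~\ref{thm:coding} provides such codes for our window.

The limit in Theorem~\ref{thm:limit} has been obtained by interpolation when the
kernel satisfies a convexity condition \cite{Mon05,AM,CKPZ}, which holds for
disassortative block models. Without convexity, there are one-sided bounds
\cite{DM} and results for special models, such as the symmetric model with two
communities \cite{YP}. To our knowledge, the existence of the limit was not known
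in the generality of Theorem~\ref{thm:limit} or Corollary~\ref{cor:sbm}.

Several of our tools are borrowed. Interpolation between coupled and uncoupled
systems, as a way to prove statements about the latter, is due to Giurgiu, Macris
and Urbanke \cite{GMU}. They control the interpolation by convexity; we control
it by monotonicity along the chain. Pinning, and the bounding of the posterior by
free and revealed boundaries, are from Montanari \cite{Mon08}. Concentration of
the empirical law of the posteriors under a small perturbation was proved by
Barbier and Panchenko \cite{BP}; we give a separate proof suited to our setting.
Comparing a solution with its own translates is the sliding method of partial
differential equations \cite{BN}, and a quantitative comparison of two BP
solutions in the degradation order appears in \cite{YP}.

\subsection{Paper outline}

Sect.~\ref{sec:recursion} gives the channel recursion that describes BP.
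Sect.~\ref{sec:sliding} contains the sliding comparison and the proof of
Theorem~\ref{thm:BP}. Sect.~\ref{sec:interp} compares the coupled and uncoupled
models, and Sect.~\ref{sec:proofs} draws the consequences. Sect.~\ref{sec:coding}
treats coding, and Sect.~\ref{sec:remarks} lists limitations and open problems.
Two auxiliary propositions are proved in the Appendix.

\section{Channel recursions}\label{sec:recursion}

We need three more operations on channels. The product $\ca\otimes\cb$ applies
$\ca$ and $\cb$ independently to the same input. The channel $\ca^{[\mu]}$
applies $\ca$ independently a Poisson number of times, with mean $\mu$. The
channel $\cC(\ca)$ places its input in a uniformly chosen argument of $W$ and
fills the other $k-1$ arguments independently from $P_X$. It reports the chosen
argument's index, the output of $W$, and the outputs of $\ca$ on the other
arguments. These operations, and mixtures, all preserve $\preceq$.

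At density $\theta$, one round of density evolution maps $(\ca_i)_{i\le n}$ to
the sequence given by $\ca_i'=\one$ for $i\le0$ and
\begin{equation}\label{eq:DE}
\ca_i'=\cS\otimes\bigotimes_{j=i}^n
\cC(\bar\ca_j)^{[k\theta(1-r)r^{j-i}]},\quad1\le i\le n.
\end{equation}
Let $\cx_i^t(\theta)$ be the result of $t$ rounds started from $\cS$ in blocks
$1,\dots,n$ and $\one$ in the seed. Let $\cg_i^t(\theta)$ be the result of $t$
rounds started from $\one$ everywhere; this describes a decoder helped by a
genie. We define $\cx_i(\theta)=\cx_i^n(\theta)$ and
$\cg_i(\theta)=\cg_i^n(\theta)$.

Let $\Phi_j$ be the mutual information, given $O$, between the source symbols and
one additional factor of position $j$.

\begin{Proposition}\label{prop:local}
Let $v$ be in block $i\ge1$ of the coupled model of density $\theta$. As
$N\to\infty$, we have $E[R(\hat p_v)]\to R(\cx_i(\theta))$ and
\begin{gather*}
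R(\cg_i(\theta))-o(1)\le E[R(p_v)]\le R(\cx_i(\theta))+o(1),\\
F(\bar\cg_j(\theta))-o(1)\le\Phi_j\le F(\bar\cx_j(\theta))+o(1).
\end{gather*}
\end{Proposition}

\begin{IEEEproof}
Explore the graph from $v$ for $n$ steps, where a step passes from a symbol
through its factors to their other arguments, and stop at seed symbols. A symbol
of block $i$ meets, in the limit, a Poisson number of factors of position $j$,
with mean $k\theta(1-r)r^{j-i}$. The blocks of their other arguments are
independent and distributed as $j-G$. The number of symbols explored is bounded
in probability, so the chance of meeting a symbol twice tends to zero. The
neighborhood therefore converges in total variation to the branching tree
described by \eqref{eq:DE}. For the same reason, the neighborhoods of a fixed
number of random symbols become disjoint and independent.

On a tree, BP computes the posterior given the observations in the tree, and the
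corresponding channel is $\cx_i(\theta)$. This gives the first claim. Discarding
all other observations gives the upper bounds. For the lower bounds, reveal the
leaves of the tree. The observations outside the tree are then independent of its
interior, and the channel becomes $\cg_i(\theta)$. For $\Phi_j$, apply this to
the $k$ arguments of the additional factor.
\end{IEEEproof}

We will often use the following fact. Suppose the number of observations of some
type is Poisson with mean $s$, and that they are i.i.d.\ given the source symbols
$\mathbf X$. If $Z$ denotes one more observation of that type, then
\begin{equation}\label{eq:poisson}
\frac{d}{ds}H(\mathbf X|O)=-I(\mathbf X;Z|O).
\end{equation}
This follows by differentiating the Poisson weights. The quantity
$I(\mathbf X;Z|O)=H(Z|O)-H(Z|\mathbf X)$ does not increase when $O$ is enlarged.
In the coupled model, $\mathbf X$ stands for the $nN$ symbols outside the seed.

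\section{The sliding comparison}\label{sec:sliding}

The geometric window has the property
\begin{equation}\label{eq:geo}
\bar\ca_{j}=(1-r)\,\ca_j+r\,\bar\ca_{j-1}.
\end{equation}
So a factor of position $j$ looks, with probability close to one, like a factor
of position $j-1$. This lets us trade one step along the chain for a small
increase in density.

\begin{Proposition}\label{prop:trade}
For every sequence $(\ca_i)_{i\le n}$, every $j\le n$ and every $\mu\ge0$,
\[
\cC(\bar\ca_{j-1})^{[\mu]}\preceq\cC(\bar\ca_j)^{[\mu r^{1-k}]}.
\]
\end{Proposition}

\begin{IEEEproof}
In one use of $\cC(\bar\ca_j)$, each of the other $k-1$ arguments is observed
through the mixture \eqref{eq:geo}. With probability $r^{k-1}$, independently of
all symbols, they all use the second component, and the receiver knows this. The
channel is then $\cC(\bar\ca_{j-1})$. Keep only these uses. Their number is
Poisson with mean $\mu$.
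\end{IEEEproof}

We now compare BP at density $\theta^+$ with the genie-aided decoder at density
$\theta$. At the start, BP is behind by the whole length of the chain. It gains
one block in each round.

\begin{Proposition}\label{prop:slide}
For $0\le t\le n$ and all $i\le n$,
\begin{equation}\label{eq:slide}
\cg_i^t(\theta)\preceq\cx^t_{i-(n-t)}(\theta^+).
\end{equation}
In particular, $\cg_i(\theta)\preceq\cx_i(\theta^+)$.
\end{Proposition}

\begin{IEEEproof}
We drop the densities from the notation: $\cg$ is taken at $\theta$ and $\cx$ at
$\theta^+$. For $t=0$ the right side of \eqref{eq:slide} is $\one$. Suppose that
\eqref{eq:slide} holds for some $t<n$, and put $a=n-t\ge1$. Taking mixtures gives
$\bar\cg^t_j\preceq\bar\cx^t_{j-a}$ for all $j\le n$. By
Prop.~\ref{prop:trade}, for every $\mu$,
\begin{equation}\label{eq:step}
\cC(\bar\cg_j^t)^{[\mu]}\preceq\cC(\bar\cx^t_{j-a})^{[\mu]}
\preceq\cC(\bar\cx^t_{j-a+1})^{[\mu r^{1-k}]}.
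\end{equation}
Let $i'=i-a+1$. We must show $\cg_i^{t+1}\preceq\cx_{i'}^{t+1}$. If $i'\le0$,
the right side is $\one$. Otherwise $1\le i'\le i$. Apply \eqref{eq:step} to each
term of \eqref{eq:DE} and substitute $j'=j-a+1$ to get
\[
\cg_i^{t+1}\preceq\cS\otimes\bigotimes_{j'=i'}^{n-a+1}
\cC(\bar\cx^t_{j'})^{[k\theta^+(1-r)r^{j'-i'}]}.
\]
Since $a\ge1$, the right side is obtained from $\cx_{i'}^{t+1}$ by discarding the
terms with $j'>n-a+1$.
\end{IEEEproof}

Theorem~\ref{thm:BP} follows from Props.~\ref{prop:local} and \ref{prop:slide}.
They also give
\begin{equation}\label{eq:Phi}
F(\bar\cx_j(\theta^+))-o(1)\le\Phi_j\le F(\bar\cx_j(\theta))+o(1).
\end{equation}

We record one more property of the recursion:
\begin{equation}\label{eq:monoDE}
\cx^t_{i+1}(\theta)\preceq\cx^t_i(\theta),\qquad i<n.
\end{equation}
It holds for $t=0$. If it holds for $t$, then
$\bar\cx^t_{j+1}\preceq\bar\cx^t_j$. For $i\ge1$, each term $j+1$ in the product
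for $\cx^{t+1}_{i+1}$ is then degraded with respect to the term $j$ in the product
for $\cx^{t+1}_i$, and the Poisson means agree. For $i\le0$ there is nothing to
prove.

\section{Comparison with the uncoupled model}\label{sec:interp}

We connect the two models by a family indexed by $\zeta\in[0,1]$. It has the
blocks of the coupled model. At each position $j$ there are Poisson numbers of
coupled factors, with mean $\zeta\theta N$, and of \emph{local} factors, with
mean $(1-\zeta)\theta N$. A local factor picks all its arguments uniformly from
block $j$. At $\zeta=1$ we have the coupled model. At $\zeta=0$ we have $n$
independent copies of the uncoupled model.

Let $\cu_i$ be the channel from a symbol of block $i$ to the whole observation
$O$. Thus $\cu_i=\one$ for $i\le0$. These channels describe the optimal decoder
at finite $N$, and they are ordered along the chain.

\begin{Proposition}\label{prop:mono}
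For all $N$, $\zeta$ and $i<n$, we have $\cu_{i+1}\preceq\cu_i$.
\end{Proposition}

\begin{IEEEproof}
We may assume $i\ge1$. Let $\cu_i'$ be the same channel in the system that has
only the blocks and positions up to $n-1$. This system is obtained by discarding
observations, so $\cu_i'\preceq\cu_i$. On the other hand, reveal all of block 1
in the full system. The factors of position 1 then involve only known symbols and
can be ignored. After lowering all indices by one, what remains is exactly the
shorter system. Hence $\cu_{i+1}\preceq\cu_i'$.
\end{IEEEproof}

Let $\Phi(i_1,\dots,i_k)$ be the mutual information, given $O$, between
$\mathbf X$ and an additional factor whose arguments are drawn uniformly from
blocks $i_1,\dots,i_k$. The next result, proved in the Appendix, says that after
pinning these arguments behave as if they were observed independently.

\begin{Proposition}\label{prop:decouple}
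Fix $m$, $\theta$, $\zeta$ and $i_1,\dots,i_k\le n$, and pin the source at level
$\eps$. Then
\[
\lim_{N\to\infty}\int_0^1\big|\Phi(i_1,\dots,i_k)
-F(\cu_{i_1},\dots,\cu_{i_k})\big|\,d\eps=0.
\]
\end{Proposition}

Let $h_N$ and $h_{m,N}$ be the conditional entropy of the source symbols given
$O$, per symbol, in the uncoupled and coupled models.

\begin{Proposition}\label{prop:interp}
For every source, kernel and density, as $N\to\infty$,
\[
-o(1)\le h_{m,N}-h_N\le\frac{\theta k^2}{m}+o(1).
\]
\end{Proposition}

\begin{IEEEproof}
Let $f(\zeta,\eps)=H(\mathbf X|O)/(nN)$ when the source is pinned at level
$\eps$. By \eqref{eq:poisson},
\begin{multline}\label{eq:dzeta}
\frac{\partial f}{\partial\zeta}=\frac\theta n\sum_{j=1}^n
\Big(\Phi(j,\dots,j)\\-E\,\Phi(j-G_1,\dots,j-G_k)\Big),
\end{multline}
where $G_1,\dots,G_k$ are independent with law \eqref{eq:G}. Consider the same
expression with each $\Phi$ replaced by the corresponding $F$. Put
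$\phi_j=F(\cu_j)$ and $G^*=\max_lG_l$. By Prop.~\ref{prop:mono},
\[
\phi_{j-G^*}\le F(\cu_{j-G_1},\dots,\cu_{j-G_k})\le\phi_j.
\]
Since $0\le\phi_j\le k$, and $\phi_j=0$ for $j\le0$, telescoping gives
$\sum_{j=1}^n(\phi_j-\phi_{j-G^*})\le kG^*$. Also $E[G^*]\le km$. So the modified
expression lies between $0$ and $\theta k^2m/n=\theta k^2/m$.

Fix $\eps_0\in(0,1]$. Integrate \eqref{eq:dzeta} over $\zeta\in[0,1]$ and average
over $\eps\in[0,\eps_0]$. By Prop.~\ref{prop:decouple} and dominated convergence,
the replacement of $\Phi$ by $F$ changes the result by $o(1)$. Hence the average
of $f(1,\eps)-f(0,\eps)$ lies in $[-o(1),\theta k^2/m+o(1)]$. By
\eqref{eq:poisson}, $|f(\zeta,\eps)-f(\zeta,0)|\le\eps$. Let $N\to\infty$ and then
$\eps_0\to0$.
\end{IEEEproof}

\section{Optimal performance of the uncoupled model}\label{sec:proofs}

\subsection{Proof of Theorem~\ref{thm:limit}}

By \eqref{eq:poisson}, $H(X|Y)-h_{m,N}$ is the integral of
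$\frac1n\sum_j\Phi_j$ over densities from $0$ to $\theta$. Put
$A=\int_0^\theta\iota_m(\tau)d\tau$. By \eqref{eq:Phi} and Fatou's lemma, all
limit points of this integral are at most $A$ and at least
\[
\int_0^\theta\iota_m(\tau r^{1-k})\,d\tau\ge r^{k-1}A\ge A-\frac{\theta k^2}m.
\]
The last step uses $1-r^{k-1}\le k/m$ and $A\le\theta k$. So all limit points of
$h_{m,N}$ lie in $[H(X|Y)-A,\;H(X|Y)-A+\theta k^2/m]$. By
Prop.~\ref{prop:interp}, all limit points of $h_N$ are within $\theta k^2/m$ of
$H(X|Y)-A$. Since $h_N$ does not depend on $m$ and $m$ is arbitrary, $h_N$
converges.

\subsection{Proof of Theorem~\ref{thm:saturation}}

For a channel $V$ with finite output alphabet and $p\in\mathcal P$, let $I(p,V)$
be the mutual information of $V$ for the input law $p$.

\begin{Lemma}\label{lem:dense}
The linear functions and the functions $p\mapsto I(p,V)$, where $V$ has binary
output and rational transition probabilities, span a dense subspace of the
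continuous functions on $\mathcal P$.
\end{Lemma}

\begin{IEEEproof}
If $V(1|x)=w_x$, then $I(p,V)$ equals $h_b(\langle p,w\rangle)$ minus a linear
function. So the closed span contains $h_b(\langle p,w\rangle)$ for all
$w\in[0,1]^q$. Given $l\ge1$, choose $c\in(0,1)$ with $h_b^{(l)}(c)\ne0$. For any
real vector $u$ and small $\delta$, the closed span contains
$h_b(c+\delta\langle p,u\rangle)$. The $l$th difference quotient in $\delta$
converges uniformly to $h_b^{(l)}(c)\langle p,u\rangle^l$. Powers of linear forms
span the polynomials, and these are dense.
\end{IEEEproof}

Fix $V$ and consider either model, with the source pinned at level $\eps$. Let
$J(\eps)$ be the mean of $I(p_v,V)$ for a uniform symbol $v$ outside the seed. It
is nonincreasing in $\eps$. Let $D(\eps,s)$ be the decrease in entropy per symbol
when every symbol is also observed through $V$ a Poisson number of times, with
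mean $s$. Such observations can be simulated from additional pinning at level
$s$. So \eqref{eq:poisson} gives
\begin{equation}\label{eq:sandwich}
sJ(\eps+s)\le D(\eps,s)\le sJ(\eps).
\end{equation}
The quantity $D(\eps,s)$ is a difference of entropies for two sources. By
Theorem~\ref{thm:limit} and Prop.~\ref{prop:interp}, it has the same limit in the
uncoupled model, as $N\to\infty$, and in the coupled model, as $N\to\infty$ and
then $m\to\infty$.

Let $\overline J(\eps)$ be the larger of the two upper limits of $J(\eps)$, taken
in these senses, and let $\underline J(\eps)$ be the smaller of the two lower
limits. By \eqref{eq:sandwich},
$\overline J(\eps+s)\le\underline J(\eps)\le\overline J(\eps)$ for all $s>0$. The
function $\overline J$ is monotone, so $\underline J=\overline J$ outside a
countable set. Exclude these sets for all the channels $V$ in
Lemma~\ref{lem:dense}. Linear functions of $p_v$ have the same mean in both
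models, because $E[p_v]=P_X$. By the lemma, for every remaining $\eps$ and every
continuous $R$, the average of $E[R(p_v)]$ has one and the same limit $R_\infty$
in both models. Averaging Theorem~\ref{thm:BP} over the blocks now gives
\eqref{eq:sat1}.

For \eqref{eq:sat2}, apply \eqref{eq:sat1} at a nonexceptional level in
$(0,\eps)$. Then use that both the optimal risk and the BP risk are nonincreasing
in the pinning level.

For \eqref{eq:sat3}, take $V=\one$, so that $J$ is the mean symbol entropy. By
Prop.~\ref{prop:interp}, the value of $D(0,\eps)$ in the coupled model exceeds
its value in the uncoupled model by at most $\theta k^2/m+o(1)$. So
\eqref{eq:sandwich} bounds the coupled $J(\eps)$ by
$R_N(\theta,0)+\theta k^2/(m\eps)+o(1)$. Apply Theorem~\ref{thm:BP}.

\subsection{Proof of Corollary~\ref{cor:sbm}}

Let $C=\max c$ and $\theta>C$. Take no side information, $k=2$, and a binary
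output with $W(1|x,x')=c(x,x')/(2\theta)$. Let $\Gamma^1$ and $\Gamma^0$ be the
directed multigraphs formed by the factors with outputs 1 and 0. Given $X_1^N$
they are independent. The multiplicities of an ordered pair are Poisson, with
means $c/(2N)$ and $(\theta-c/2)/N$ respectively. The divergence of a Poisson law
of mean $a$ from one of mean $b$ is at most $(a-b)^2/b$ nats. Comparing each pair
with the mean $\theta/N$, we get
\[
0\le I(X_1^N;O)-I(X_1^N;\Gamma^1)\le I(X_1^N;\Gamma^0)
\le\frac{NC^2}{4\theta\ln q}.
\]
The directions in $\Gamma^1$ carry no information. Without them, $\Gamma^1$ can
be coupled with $\Gamma$ so that the expected number of differing edges and loops
is $O(1)$. The difference has entropy $O(\log N)$, and so the two mutual
informations differ by $O(\log N)$. By Theorem~\ref{thm:limit},
$\frac1NI(X_1^N;O)$ converges. Hence the limit points of
$\frac1NI(X_1^N;\Gamma)$ lie in an interval of length $O(1/\theta)$. Let
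$\theta\to\infty$.

\section{Performance of the sparse transform}\label{sec:coding}

Here the kernel outputs $(B,Z)$, where $B$ is uniform and $Z$ is the output of
$W_0$ on $B+X_1+\dots+X_k$. Known arguments can be absorbed into $B$, so setting
the seed to zero is equivalent to drawing it from the source. A fixed number
$\lceil\tau K\rceil$ of factors gives the same limiting neighborhoods as the
coupled model of density $\tau$. Write $P_e$ for the risk function
$1-\max_xp(x)$. The following bound is proved in the Appendix.

\begin{Proposition}\label{prop:mix}
For this kernel and every channel $\ca$,
\[
F(\ca)\ge I(W_0)-2q\,e^{-c_qkP_e(\ca)}.
\]
\end{Proposition}

\subsection{Proof of Theorem~\ref{thm:coding}}

Let $h=H(X|Y)$, and define $\theta$ by $\theta^+=\tau$. By \eqref{eq:monoDE},
$P_e(\bar\cx_j(\tau))$ is nondecreasing in $j$. Let $L$ be the number of
positions $j\in\{1,\dots,n\}$ at which it exceeds $\eps/3$. These are the last
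$L$ positions. At each of them, \eqref{eq:Phi}, Prop.~\ref{prop:mix} and the
choice of $k$ give
\[
\Phi_j\ge I(W_0)-\frac{\eps}{4T}-o(1)
\]
in the coupled model of density $\theta$.

Consider the information that the factors of these positions provide about
$\mathbf X$, given all other observations. Raise their density gradually from $0$
to $\theta$. By \eqref{eq:poisson}, the information is at least
$\theta N\sum_{j>n-L}\Phi_j$. It is also at most the entropy, given the side
information, of the symbols that these factors touch. The last $L$ blocks
contribute at most $LNh$. The expected number of arguments in earlier blocks is
at most $\theta Nk\sum_{l\ge1}r^l\le\theta Nkm$. Dividing by $N$ and passing to
the limit, we find
\[
L\Big(\theta I(W_0)-\frac\eps4-h\Big)\le Tkm.
\]
Now $\theta\ge\tau-Tk/m\ge\tau-\eps/4$ and $I(W_0)\le1$, so the bracket is at
least $\eps/2$. Thus $L/n\le2Tk/(m\eps)\le\eps/3$.

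Finally, by the definition of $\bar\cx_j$,
\[
\sum_{j=1}^nP_e(\bar\cx_j(\tau))=\sum_{i=1}^n(1-r^{n-i+1})P_e(\cx_i(\tau)).
\]
The left side is at most $n\eps/3+L$, and $\sum_{i}r^{n-i+1}\le m$. So the
average of $P_e(\cx_i(\tau))$ is at most $\eps/3+\eps/3+1/m\le\eps$.

\subsection{Proof of Corollary~\ref{cor:polar}}

Take $W_0$ noiseless and $M=\lceil(h+\eps)K\rceil$. By Theorem~\ref{thm:coding}
and Fano's inequality, the entropy that remains after $S_1^M$ is at most
$K\eps'+o(K)$, where $\eps'=\eps+h_b(\eps)$. The chain rule then gives, up to
$o(K)$,
\[
\sum_{l>M}H_l\le K\eps',\qquad\sum_{l\le M}(1-H_l)\le K(\eps+\eps').
\]
The indices between $hK$ and $M$ contribute at most $\eps K+1$. Adding the three
bounds proves the claim.

\subsection{Block error probability}

Given a DMC of capacity $C>0$ bits, choose a large prime $q$ and a map from
$\mathbb Z_q$ to its inputs that approximates an optimal input law. The resulting
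channel $W_0$ has $I(W_0)\log_2q$ as close to $C$ as desired. Add a known uniform
mask to the data, so that the source is uniform, and take
$\tau=(1+\eps)/I(W_0)$. The rate is $I(W_0)\log_2q/(1+\eps)$ bits per channel use.

The neighborhoods of two random symbols are asymptotically independent. So the
fraction of wrong BP decisions has vanishing variance, and it is below $2\eps$
with probability tending to one. For every $\gamma>0$ there are $\delta>0$ and
binary codes of rate at least $1-\gamma$ that can be encoded, and decoded from any
fraction $\delta$ of errors, in linear time \cite{GI}. Pack
$\lfloor b\log_2q\rfloor$ coded bits into each group of $b$ symbols, with $b$
large and fixed, and choose $\eps<\delta/(2b)$. The block error probability then
tends to zero. The total complexity is linear in the block length, and the rate
is arbitrarily close to $C$.

\section{Concluding remarks}\label{sec:remarks}

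\subsection{Limitations}

All results let $N\to\infty$ with $m$ fixed. They give no bound on block length
as a function of the gap to capacity, and in that respect they do not improve on
polar codes. The graphs are random. Also, Theorem~\ref{thm:saturation} changes
the graph: it gives no algorithm for a given uncoupled instance, which may well
be hard.

\subsection{Other ensembles}

Poisson degrees were used to turn the discarding of factors into a change of
density. The geometric window was used in \eqref{eq:geo}. It would be useful to
have a comparison of the same generality for prescribed degrees and for windows
of bounded support.

\subsection{A variational formula}

Theorem~\ref{thm:limit} determines the limiting entropy by a recursion. For convex
kernels, the limit is also known to be an extremum of the Bethe functional
\cite{CKPZ}. We do not know whether, for every kernel, it equals the largest
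Bethe entropy among the fixed points of uncoupled density evolution.

\appendix

\subsection{Proof of Proposition~\ref{prop:decouple}}

We begin with a variance bound. Consider countably many independent pairs
$(X_v,Y_v)$ and a Poisson family of factors, of finite expected size $M$, each
with at most $Q$ possible outputs. Let $\mathcal G$ record the types and arguments
of the factors, let $\mathbf Z$ be their outputs, and let $d_v$ be the number of
factors that touch $v$.

\begin{Lemma}\label{lem:var}
The variable $\Xi=-\ln P(\mathbf Z|\mathbf Y,\mathcal G)$ satisfies
\[
{\rm Var}(\Xi)\le(\ln Q+2)^2\Big(M+\sum_vE[d_v^2]\Big).
\]
\end{Lemma}

\begin{IEEEproof}
If $U$ takes at most $Q'$ values, then under any conditioning $-\ln P(U)$ exceeds
$\ln Q'+t$ with probability at most $e^{-t}$. So its second moment is at most
$(\ln Q'+2)^2$.

Attach to each factor the independent randomness that generates its output. Then
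$\Xi$ is a function of two independent objects, the pairs and a Poisson process.
Its variance is at most the sum of the two expected conditional variances.

For the Poisson process we use the Poincar\'e inequality
\cite[Theorem~18.7]{LP}: the variance is at most the mean square change caused by
adding one point, integrated against the intensity. Adding a factor changes $\Xi$
by minus the logarithm of the conditional probability of its output. This part
is thus at most $(\ln Q+2)^2M$.

For the pairs we use the Efron--Stein inequality: the variance is at most
$\sum_vE[(\Xi-\Xi_v)^2]$, for any $\Xi_v$ that does not depend on $(X_v,Y_v)$.
Define $\Xi_v$ like $\Xi$, with the factors that touch $v$ omitted. Then
$\Xi-\Xi_v$ is minus the logarithm of the conditional probability of $d_v$
outputs, and it vanishes if $d_v=0$. Its second moment is at most
$(\ln Q+2)^2E[d_v^2]$.
\end{IEEEproof}

In our systems the $d_v$ are Poisson with bounded means whose sum is $O(N)$. Seed
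values and pinned values are part of $\mathbf Y$. So the lemma gives a bound
$O(N)$, uniformly in the pinning level.

Say that a nonnegative quantity is \emph{negligible} if its expectation,
integrated over $\eps\in[0,1]$, tends to zero as $N\to\infty$. Let $v_l$ be
independent uniform symbols of the blocks $i_l$, $1\le l\le k$. Their indices are
included in all conditioning below. We use repeatedly that a nonincreasing
function $e$ with values in $[0,1]$ satisfies
\begin{equation}\label{eq:tele}
\int_0^1\big(e(\eps)-e(\eps+s)\big)\,d\eps\le s.
\end{equation}

\emph{Step 1: the joint posterior is nearly a product.} Let $e_l(\eps)$ be
$H(X_{v_l}|O)$ at pinning level $\eps$, and fix $s>0$. Raising the level by $s$
reveals a Poisson number, with mean $sN$, of uniform draws from each block outside
the seed. With probability $1-o(1)$ there are at least $k$ draws in each of these
blocks, and they can play the role of $v_1,\dots,v_{l-1}$. Hence
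\[
H(X_{v_l}|O,X_{v_1},\dots,X_{v_{l-1}})\ge e_l(\eps+s)-o(1).
\]
The mean divergence of the joint posterior of $X_{v_1},\dots,X_{v_k}$ from
$p_{v_1}\times\dots\times p_{v_k}$ is therefore at most
$\sum_l(e_l(\eps)-e_l(\eps+s))+o(1)$. By \eqref{eq:tele}, and since $s$ is
arbitrary, it is negligible.

Let $\varphi(p^1,\dots,p^k)$ be the mutual information of $W$ for the input law
$p^1\times\dots\times p^k$. Let $\pi_i$ be the empirical law of the $p_v$ in
block $i$. By Pinsker's inequality and the uniform continuity of mutual
information,
\begin{equation}\label{eq:step1}
\Big|\Phi(i_1,\dots,i_k)-E\int\varphi\,d\pi_{i_1}\cdots d\pi_{i_k}\Big|
\end{equation}
is negligible.

\emph{Step 2: the laws $\pi_i$ concentrate.} Put $\bar\pi_i=E[\pi_i]$. This is the
law of the posterior of $\cu_i$. We claim that $|\int f\,d(\pi_i-\bar\pi_i)|$ is
negligible for every continuous $f$. By Lemma~\ref{lem:dense} it is enough to
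treat two cases.

If $f$ is linear, then $\int f\,d\pi_i$ is the conditional expectation, given
$O$, of an average of $N$ bounded i.i.d.\ terms. Its variance is $O(1/N)$.

Let $f(p)=I(p,V)$. For a seed block, $\int f\,d\pi_i=0$, so assume $i\ge1$. Write
$J(O)=\int f\,d\pi_i$ and $\bar J(\eps)=E[J(O)]$. The function $\bar J$ is
nonincreasing, with values in $[0,1]$. Let $O'$ consist of a Poisson number, with
mean $sN$, of observations of uniform symbols of block $i$ through $V$. Define
\[
\psi(o)=\frac1{sN}\,I(\mathbf X;O'\,|\,O=o).
\]
The observations in $O'$ are independent given $\mathbf X$, so $\psi(O)\le J(O)$.
As in \eqref{eq:sandwich}, $E[\psi(O)]\ge\bar J(\eps+s)$.

Let $\mathcal G'$ and $\mathbf Z'$ be the locations and the outputs in $O'$. Then
$sN\psi(O)=E[\xi|O]$, where
\[
\xi=\log_qP(\mathbf Z'|\mathbf X,\mathcal G')-\log_qP(\mathbf Z'|O,\mathcal G').
\]
Up to a constant factor, the first term is a variable of the kind in
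Lemma~\ref{lem:var}, with side information $Y=X$. The second is a difference of
two such variables, one with and one without the factors of $O'$. So
${\rm Var}(\xi)=O(N)$, and $E|\psi-E\psi|=o(1)$ for fixed $s$. It follows that
\begin{align*}
E|J(O)-\bar J(\eps)|&=2E\big[(\bar J(\eps)-J(O))_+\big]\\
&\le2E\big[(\bar J(\eps)-\psi(O))_+\big]\\
&\le2\big(\bar J(\eps)-\bar J(\eps+s)\big)+o(1).
\end{align*}
By \eqref{eq:tele}, and since $s$ is arbitrary, the claim follows.

\emph{Step 3.} The continuous function $\varphi$ is a uniform limit of finite sums
of products $f_1(p^1)\cdots f_k(p^k)$. By Step 2, we may replace each $\pi_{i_l}$
by $\bar\pi_{i_l}$ in \eqref{eq:step1} with negligible error. The resulting
integral is $F(\cu_{i_1},\dots,\cu_{i_k})$.

\subsection{Proof of Proposition~\ref{prop:mix}}

Let $S=X_1+\dots+X_k$ and $U=S+B$, and let $A$ be the $k$ outputs of $\ca$. The
variable $U$ is uniform, and $(A,B)\to U\to Z$ is a Markov chain. Hence
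\begin{align*}
I(W_0)-F(\ca)&=I(A,B;Z)\\
&\le I(A,B;U)=1-H(S|A).
\end{align*}
Let $p$ be the posterior of $\ca$, and let
$\tilde p(t)=\sum_xp(x)e^{2\pi\mathrm{i}tx/q}$. Given $A$, the law of $S$ is the
convolution of $k$ independent copies of $p$. Bounding its divergence from the
uniform law by the $\chi^2$ divergence gives
\[
1-H(S|A)\le\frac1{\ln q}\sum_{t=1}^{q-1}\big(E|\tilde p(t)|^2\big)^k.
\]
Since $q$ is prime, for $t\ne0$ we have
\begin{align*}
1-|\tilde p(t)|^2&=\sum_{x\ne x'}p(x)p(x')\Big(1-\cos\frac{2\pi t(x-x')}q\Big)\\
&\ge c_q\Big(1-\sum_xp(x)^2\Big)\ge c_q\big(1-\max_xp(x)\big).
\end{align*}
So $E|\tilde p(t)|^2\le e^{-c_qP_e(\ca)}$. Finally, $(q-1)/\ln q\le2q$.

\begin{thebibliography}{99}

\bibitem{Arikan} E.~Ar{\i}kan, ``Channel polarization: A method for constructing
capacity-achieving codes for symmetric binary-input memoryless channels,''
\emph{IEEE Trans. Inf. Theory}, vol.~55, no.~7, 2009.

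\bibitem{KRU13} S.~Kudekar, T.~Richardson, and R.~Urbanke, ``Spatially coupled
ensembles universally achieve capacity under belief propagation,'' \emph{IEEE
Trans. Inf. Theory}, vol.~59, no.~12, 2013.

\bibitem{FZ} A.~J. Felstr\"om and K.~Sh. Zigangirov, ``Time-varying periodic
convolutional codes with low-density parity-check matrix,'' \emph{IEEE Trans.
Inf. Theory}, vol.~45, no.~6, 1999.

\bibitem{KRU11} S.~Kudekar, T.~Richardson, and R.~Urbanke, ``Threshold saturation
via spatial coupling: Why convolutional LDPC ensembles perform so well over the
BEC,'' \emph{IEEE Trans. Inf. Theory}, vol.~57, no.~2, 2011.

\bibitem{YJNP} A.~Yedla, Y.-Y. Jian, P.~S. Nguyen, and H.~D. Pfister, ``A simple
proof of Maxwell saturation for coupled scalar recursions,'' \emph{IEEE Trans.
Inf. Theory}, vol.~60, no.~11, 2014.

\bibitem{KYMP} S.~Kumar, A.~J. Young, N.~Macris, and H.~D. Pfister, ``Threshold
saturation for spatially coupled LDPC and LDGM codes on BMS channels,''
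\emph{IEEE Trans. Inf. Theory}, vol.~60, no.~12, 2014.

\bibitem{DJM} D.~L. Donoho, A.~Javanmard, and A.~Montanari,
``Information-theoretically optimal compressed sensing via spatial coupling and
approximate message passing,'' \emph{IEEE Trans. Inf. Theory}, vol.~59, no.~11,
2013.

\bibitem{LyuHe} J.~Lyu and G.~He, ``SC-LDPC codes over $\mathbb F_q$: Minimum
distance, decoding analysis and threshold saturation,'' arXiv:2512.24232.

\bibitem{Kasai} K.~Kasai, ``Spatially coupled MacKay--Neal codes achieve capacity
on BMS channels at fixed degrees,'' arXiv:2609.15526.

\bibitem{AU} V.~Aref and R.~Urbanke, ``Universal rateless codes from coupled LT
codes,'' arXiv:1108.0535.

\bibitem{Mon05} A.~Montanari, ``Tight bounds for LDPC and LDGM codes under MAP
decoding,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, no.~9, 2005.

\bibitem{AM} E.~Abbe and A.~Montanari, ``Conditional random fields, planted
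constraint satisfaction, and entropy concentration,'' \emph{Theory of Computing},
vol.~11, 2015.

\bibitem{CKPZ} A.~Coja-Oghlan, F.~Krzakala, W.~Perkins, and L.~Zdeborov\'a,
``Information-theoretic thresholds from the cavity method,'' \emph{Adv. Math.},
vol.~333, 2018.

\bibitem{DM} T.~Dominguez and J.-C. Mourrat, ``Mutual information for the sparse
stochastic block model,'' \emph{Ann. Probab.}, vol.~52, 2024.

\bibitem{YP} Q.~Yu and Y.~Polyanskiy, ``Ising model on locally tree-like graphs:
Uniqueness of solutions to cavity equations,'' \emph{IEEE Trans. Inf. Theory},
vol.~70, 2024.

\bibitem{GMU} A.~Giurgiu, N.~Macris, and R.~Urbanke, ``Spatial coupling as a proof
technique and three applications,'' \emph{IEEE Trans. Inf. Theory}, vol.~62,
no.~10, 2016.

\bibitem{Mon08} A.~Montanari, ``Estimating random variables from random sparse
observations,'' \emph{Eur. Trans. Telecommun.}, vol.~19, no.~4, 2008.

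\bibitem{BP} J.~Barbier and D.~Panchenko, ``Strong replica symmetry in
high-dimensional optimal Bayesian inference,'' \emph{Commun. Math. Phys.},
vol.~393, 2022.

\bibitem{BN} H.~Berestycki and L.~Nirenberg, ``On the method of moving planes and
the sliding method,'' \emph{Bol. Soc. Brasil. Mat.}, vol.~22, 1991.

\bibitem{GI} V.~Guruswami and P.~Indyk, ``Linear-time encodable/decodable codes
with near-optimal rate,'' \emph{IEEE Trans. Inf. Theory}, vol.~51, no.~10, 2005.

\bibitem{LP} G.~Last and M.~Penrose, \emph{Lectures on the Poisson Process}.
Cambridge University Press, 2017.

\end{thebibliography}

\end{document}
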